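\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[letterpaper,total={5.5in,8in}]{geometry}
\usepackage[colorlinks=true]{hyperref}
\setenumerate{label={\rm\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\epsilon}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\DeclareMathOperator{\Eta}{\mathbf{H}}
\DeclareMathOperator{\pr}{\mathbf{P}}
\DeclareMathOperator{\ex}{\mathbf{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\large\bf Heights, entropy, and the sum-product exponent $11/8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every finite subset $A$ of a field of characteristic zero is shown to satisfy
$|A+A|^3|AA|^5\ge|A|^{11-o(1)}$. In particular, one of $A+A$ and $AA$ has at
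least $|A|^{11/8-o(1)}$ elements; the previous exponent over $\RR$ was
$135/101$. The main step is an inequality which says that the difference and
the ratio of two conditionally independent random variables share much
information. It is proved with heights and the product formula, and it takes
the place of incidence geometry. From it we first derive a sharp bound on
the third multiplicative energy, and a sharp lower bound on the R\'enyi
entropies of $X(Y+Z)$ of order less than one. The sum-product estimate then
follows from the submodularity of entropy.
\end{abstract}

\section{Introduction}

Entropy has become a standard tool in additive combinatorics, notably through
the work of Tao~\cite{tao} and the proof of Marton's conjecture~\cite{ggmt}.
It has recently been applied to the sum-product
problem~\cite{mo,ggk,li}, so far without reaching the exponents given by
geometric arguments. In this paper we combine it with an arithmetic argument
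and go beyond those exponents.

For a finite subset $A$ of a field $F$, the \emph{sumset} and the
\emph{product set} are
$$A+A=\{a+b:a,b\in A\},\qquad AA=\{ab:a,b\in A\}.$$
Erd\H{o}s and Szemer\'edi~\cite{es} proved that
\begin{equation}\label{eqsp}
\max\{|A+A|,|AA|\}\ge |A|^{\gamma-o(1)}
\end{equation}
for $A\subseteq\ZZ$ and some $\gamma>1$, and conjectured that one can take
$\gamma=2$. The conjecture is open over $\ZZ$. Over $\RR$ it was disproved by
Bloom, Sawin, Schildkraut, and Zhelezov~\cite{bssz}.

On the positive side, Elekes~\cite{elekes} obtained $\gamma=5/4$ over $\RR$,
and Solymosi~\cite{solymosi} obtained $\gamma=4/3$. Konyagin and
Shkredov~\cite{ks} were the first to pass $4/3$. After a series of refinements,
including~\cite{rs,bloom,cushman}, the best exponent we know of in the
literature, for $\RR$ or for $\ZZ$, is $135/101=1.3366\ldots$, due to Zhang,
Wang, and Zeng~\cite{zwz}. An exponent slightly above $4/3$ is also known over
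$\CC$~\cite{bl}. Our main result, proved in Section~6, gives
$\gamma=11/8=1.375$ in all of these settings.

\begin{theorem}\label{thmmain}
Let $A$ be a finite subset of a field of characteristic zero. Then, for every
$\eps>0$,
$$|A+A|^3\,|AA|^5\gg_\eps |A|^{11-\eps}.$$
In particular, $\max\{|A+A|,|AA|\}\gg_\eps|A|^{11/8-\eps}$.
\end{theorem}

The first inequality is attained, up to the $\eps$, by geometric progressions.
It shows that $|AA|\le M|A|$ forces $|A+A|\gg_\eps M^{-5/3}|A|^{2-\eps}$. A
bound of this form with a much larger power of $M$ follows from the
results of~\cite{ggmt} and the theory of unit equations; see~\cite{mudgal}.

One ingredient of the proof concerns the \emph{third multiplicative energy} of
finite sets $A,B\subseteq F^*$,
$$E_3(A,B)=\sum_{z\in F^*}|A\cap zB|^3.$$
Over $\RR$, the Szemer\'edi--Trotter theorem bounds this by
$|A+A|^2|B|^2/|A|$, up to a logarithmic factor; see, e.g.,~\cite{lrn}. In
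Section~5 we gain a factor of $|A+A|/|A|$.

\begin{theorem}\label{thmenergy}
Let $F$ have characteristic zero, and let $A,B\subseteq F^*$ be finite. Then,
for every $\eps>0$,
$$E_3(A,B)\ll_\eps \bigl(|A||B|\bigr)^\eps\,|A+A|\,|B|^2.$$
\end{theorem}

Up to the $\eps$, this is sharp both when $A=B=\{1,\dots,n\}$ and when $A=B$ is
a geometric progression.

Our starting point was the paper of Gavalakis, Goh, and
Kontoyiannis~\cite{ggk}. They show, with an incidence theorem, that
independent random variables $X,Y,Z$ of min-entropy at least $m$ satisfy
$\Eta(X(Y+Z))\ge 3m/2-O(1)$ in characteristic zero. They compare this with an
upper bound of M\'ath\'e and O'Regan~\cite{mo} that comes from submodularity,
and obtain an entropic form of~\eqref{eqsp} with $\gamma=7/6$. Li~\cite{li}
later proved an inequality involving only Shannon entropy, with coefficient
$8/7$. The problem of replacing $3/2$ by $2$, and the related conjecture
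$|A(A+A)|\ge|A|^{2-o(1)}$, are singled out in~\cite[Section~3]{ggk}. As a
by-product of our method we get the coefficient $2$ for every R\'enyi entropy
of order less than one. We do not obtain it for Shannon entropy.

\begin{theorem}\label{thmrenyi}
Let $0<\alpha<1$ and $\eps>0$. Let $X,Y,Z$ be independent, finitely supported
random variables in a field of characteristic zero, each of min-entropy at
least $m\ge0$. Then
$$\Eta_\alpha\bigl(X(Y+Z)\bigr)\ge(2-\eps)m-O_{\alpha,\eps}(1).$$
In particular, $|A(B+C)|\gg_\eps n^{2-\eps}$ whenever $|A|=|B|=|C|=n$.
\end{theorem}

All three theorems come from one inequality. Fix finite sets
$S,T\subseteq F^*$ and a function $\tau:T\to[1,\infty)$, and write
$\tau(T)=\sum_{t\in T}\tau(t)$. Call a pair $(x,y)$ of nonzero elements
\emph{good} if
$$x-y\in S\qquad\hbox{and}\qquad y/x\in T,$$
and \emph{bad} otherwise. A \emph{rectangle} is a product $B\times C$ of two
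disjoint finite subsets of $F^*$, and its \emph{width} is $\min\{|B|,|C|\}$. A
\emph{packing} is a finite family of rectangles $B_i\times C_i$, with weights
$w_i>0$, such that the rectangles containing any given good pair $(x,y)$ have
total weight at most $\tau(y/x)$. Its \emph{mass} and its \emph{bad mass} are
$$W=\sum_i w_i|B_i||C_i|,\qquad
W^*=\sum_i w_i\bigl|\{\hbox{bad pairs in }B_i\times C_i\}\bigr|.$$
A good pair is determined by its difference and its ratio, so
\begin{equation}\label{eqtrivial}
W\le|S|\,\tau(T)+W^*.
\end{equation}
The next theorem, proved in Sections~2--4, improves this by the width of the
rectangles.

\begin{theorem}\label{thmpacking}
For every $\eps>0$ there is $N_0$ such that the following holds for all
$N\ge N_0$ and all fields $F$ of characteristic zero. If $|S|\le N$,
$\tau(T)\le N$, and $n\le N$ is a positive integer, then every packing by
rectangles of width at least $n$ satisfies
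$$W\le N^\eps\biggl(\frac{|S|\,\tau(T)}{n}+W^*\biggr).$$
\end{theorem}

A packing defines random variables $X,Y$ that are independent and uniform once
the rectangle is given. Informally, the theorem says that $X-Y$ and $Y/X$ then
share $\log n$ units of information, with probability at least $N^{-o(1)}$.
For integers of moderate size there is a simple reason. A prime slightly
smaller than $n$ divides many differences within any set of $n$ integers, and
a prime factor of $x-y$ can usually be read off both from $x-y$ and from
$1-y/x$. In general, we show in Section~2 that a rectangle either has many
such rare congruences, or gives rise to nearly orthogonal vectors in a Hilbert
space. The second case is treated by a spectral argument in Section~3, and the
first by induction on the width in Section~4. The theorem is false in positive
characteristic, as one sees by splitting $F^*$ in half when $F$ is finite.

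\paragraph{Definitions and notation.}
Logarithms are natural unless a base is shown. The notations $X\ll Y$,
$Y\gg X$ and $X=O(Y)$ mean that $X\le CY$ with $C$ absolute; subscripts list
any parameters on which $C$ may depend. We write $\ex_{y\in Y}$ for the average
over a finite set $Y$. A \emph{power of two} is one of $1,2,4,\dots$. For
finite $A\subseteq F^*$, let
$$r_A(t)=\bigl|\{(x,y)\in A^2:y/x=t\}\bigr|=r_A(1/t),\qquad
E(A)=\sum_t r_A(t)^2.$$

If $X$ is finitely supported with mass function $p$, its \emph{Shannon
entropy} is $\Eta(X)=-\sum_x p(x)\log p(x)$, its \emph{R\'enyi entropy} of
order $\alpha\ne1$ is $\Eta_\alpha(X)=(1-\alpha)^{-1}\log\sum_xp(x)^\alpha$, and
its \emph{min-entropy} is $\Eta_\infty(X)=-\log\max_xp(x)$. Each is at most the
logarithm of the size of the support, and $\Eta_\infty\le\Eta_2\le\Eta$.
\emph{Submodularity}~\cite{tao} is the fact that, if $Y_0$ is determined by
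each of $Y_1$ and $Y_2$, then
\begin{equation}\label{eqsubmod}
\Eta(Y_0)+\Eta(Y_1,Y_2)\le\Eta(Y_1)+\Eta(Y_2).
\end{equation}

\section{Heights and equidistribution}

The goal of this section is Proposition~\ref{propdichotomy}, which describes a
single rectangle in a number field $K$. No implied constant will depend on
$K$. The argument plays the product formula against the positivity of a sum of
squares, as in Gallagher's larger sieve~\cite{gallagher} and in the energy
approach to the equidistribution of points of small height~\cite{frl}. The
idea of doing this for a combinatorial configuration, with random grids at the
infinite places, is not ours; to our knowledge it is due to~\cite{openai}.

For a place $v$ of $K$, let $|\cdot|_v$ extend the usual or the $p$-adic
absolute value on $\QQ$, and let $d_v=[K_v:\QQ_v]/[K:\QQ]$. The weights $d_v$ of
the archimedean places sum to $1$, and the product formula states that
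$\sum_vd_v\log|z|_v=0$ for $z\ne0$. The \emph{height}
$h(z)=\sum_vd_v\log^+|z|_v$ satisfies~\cite[Chapter~1]{bg}
$$h(1/z)=h(z),\quad h(zz')\le h(z)+h(z'),\quad h(z\pm z')\le h(z)+h(z')+1.$$
Thus $h(z/z')$ is a pseudometric on $K^*$, and for each $x\in K$,
$$d_x(y,y')=h\Bigl(\frac{x-y}{x-y'}\Bigr)$$
is a pseudometric on $K\setminus\{x\}$. It is unchanged when an invertible
affine map is applied to $x,y,y'$. If these three points have height at most
$R\ge1$, then $h(x-y)\le3R$ and $d_x(y,y')\le6R$.

We need one result about points of small height.

\begin{theorem}[Beukers and Zagier~\cite{bz}; see also~\cite{bs}]\label{thmbz}
There is an absolute constant $c_0>0$ with the following property. Let $a,b$
be nonzero algebraic numbers, and suppose that $(1,1)$, $(z_1,z_1')$,
$(z_2,z_2')$ are distinct solutions of $az+bz'=1$ in nonzero algebraic numbers.
Then one of $z_1,z_1',z_2,z_2'$ has height at least $c_0$.
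\end{theorem}

For distinct $x,x',y_0,y_1,y_2\in K$, the theorem applies to
$$z_i=\frac{x-y_i}{x-y_0},\qquad z_i'=\frac{x'-y_i}{x'-y_0},\qquad
a=\frac{x-y_0}{x-x'},\qquad b=1-a.$$
Hence \emph{a set of three points has $d_x$-diameter less than $c_0$ for at
most one $x$ outside it.}

Next we map $K^*$ into a Hilbert space. Let
$\phi(\lambda)=\operatorname{sgn}(\lambda)\sqrt{|\lambda|}$, and put
$$\Phi(z)=\bigl(\sqrt{d_v}\,\phi(\log|z|_v)\bigr)_v\in\ell^2,\qquad
\hbox{so that}\quad\|\Phi(z)\|^2=2h(z).$$

\begin{lemma}\label{lemmonotone}
If $z_1,z_2,z_1',z_2'\in K^*$ have height at most $R$, and
$z_1/z_2=z_1'/z_2'$, then
$$\ip{\Phi(z_1)-\Phi(z_2)}{\Phi(z_1')-\Phi(z_2')}\ge\frac{h(z_1/z_2)^2}{8R}.$$
\end{lemma}

\begin{proof}
Let $\lambda_v=\log|z_1/z_2|_v$, and let $M_v$ be the sum of
$\bigl|\log|z|_v\bigr|$ over the four given numbers $z$. Places with $M_v=0$
can be ignored. Since $\phi'\ge1/(2\sqrt{M_v})$ on $[-M_v,M_v]$, the inner
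product is at least
$$\sum_v\frac{d_v\lambda_v^2}{4M_v}\ge
\frac{\bigl(\sum_vd_v|\lambda_v|\bigr)^2}{4\sum_vd_vM_v}
\ge\frac{4h(z_1/z_2)^2}{32R}.\qedhere$$
\end{proof}

We now define a measure space $\Omega$ of partitions of $K$. Each
$\omega\in\Omega$ has a place $v$ and a radius $r>0$. If $v$ is
nonarchimedean, the cells of $\omega$ are the closed balls of radius $r$. If
$v$ is archimedean, we regard $K$ as a subfield of $\CC$ through $v$, and the
cells are those of a grid of half-open squares of diameter $r$, with a
uniformly random rotation and translation. The measure $d\omega$ at the place
$v$ is $d_v\,dr/r$, multiplied in the archimedean case by the law of the grid.
Every cell has diameter at most $r$. We call $\omega$ \emph{fine} if $r<1$, and
\emph{coarse} otherwise.

\begin{lemma}\label{lempartitions}
Let $z\ne z'$. The set of fine $\omega$ for which $z,z'$ share a cell has
measure at most $h(z-z')$. The set of coarse $\omega$ that separate $z$ from
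$z'$ has measure at most $h(z-z')+2$. The difference between these two measures
does not depend on $z$ and $z'$.
\end{lemma}

\begin{proof}
At the place $v$ and radius $r$, the points share a cell with probability
$\psi_v(|z-z'|_v/r)$, for a function $\psi_v$ that vanishes on $(1,\infty)$. If
$v$ is nonarchimedean then $\psi_v=1$ on $[0,1]$, and if $v$ is archimedean
then $1-\psi_v(u)\le2u$. Integrating over $r$ and summing over $v$ gives the
two bounds. The substitution $r\mapsto|z-z'|_v\,r$ shows that
$$\int_0^\infty\bigl(\psi_v(|z-z'|_v/r)-\mathbf{1}_{\{r\ge1\}}\bigr)\frac{dr}{r}
=C_v-\log|z-z'|_v,$$
where $C_v$ depends only on $v$ and vanishes if $v$ is nonarchimedean. The last
assertion is now the product formula.
\end{proof}

For a finite set $Y\subseteq K$ with $|Y|\ge2$ and a cell $Q$, let
$\mu_Y(Q)=|Y\cap Q|/|Y|$, and let $\mu_Y^{(2)}(Q)$ be the proportion of pairs of
distinct points of $Y$ that lie in $Q$. Then
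\begin{equation}\label{eqpairs}
\mu_Y^{(2)}=\mu_Y^2-\frac{\mu_Y(1-\mu_Y)}{|Y|-1},\qquad
\mu_Y^2\le\mu_Y^{(2)}+\frac{\mu_Y}{|Y|}.
\end{equation}
If $X$ and $Y$ are disjoint, averaging the last assertion of
Lemma~\ref{lempartitions} over pairs gives
\begin{equation}\label{eqidentity}
\int\sum_{Q}\bigl(\mu_X^{(2)}+\mu_Y^{(2)}-2\mu_X\mu_Y\bigr)(Q)\,d\omega=0,
\end{equation}
where $Q$ runs over the cells of $\omega$. Define the \emph{discrepancy} of two
sets $Y,Y'$ to be $\mathcal D(Y,Y')=\int\sum_Qe(Q)\,d\omega$, where
$$e=\begin{cases}(\mu_Y-\mu_{Y'})^2&\hbox{if $\omega$ is coarse,}\\
\min\bigl\{(\mu_Y-\mu_{Y'})^2,\ \mu_Y^{(2)}+\mu_{Y'}^{(2)}\bigr\}
&\hbox{if $\omega$ is fine.}\end{cases}$$
Sets of small discrepancy give nearly the same averages of $\Phi$.

\begin{lemma}\label{lemmeans}
Let $0<\zeta<1/2$ and $R\ge1$. Let $x\in K$, and let
$Y,Y'\subseteq K\setminus\{x\}$ be finite sets with at least $1/\zeta$ elements
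each. Suppose that $x$ and the points of $Y\cup Y'$ have height at most $R$,
and that $\mathcal D(Y,Y')\ll\zeta R$. Then, for every $a\in K^*$,
$$\bigl\|\ex_{y\in Y}\Phi\bigl(a(x-y)\bigr)
-\ex_{y\in Y'}\Phi\bigl(a(x-y)\bigr)\bigr\|^2\ll\zeta^{1/8}R.$$
\end{lemma}

\begin{proof}
Let $G_v$ and $G_v'$ be the distribution functions of $\log|x-y|_v$, for $y$
uniform on $Y$ and on $Y'$ respectively, and let $\Delta_v=G_v-G_v'$. We claim
that
\begin{equation}\label{eqcdf}
\sum_vd_v\int|\Delta_v|\ll R,\qquad\sum_vd_v\int\Delta_v^2\ll\zeta^{1/4}R.
\end{equation}
The first sum is at most $2\ex_{y\in Y}\ex_{y'\in Y'}d_x(y,y')\le12R$.

For the second, put $\theta=\zeta^{1/4}$, and consider $\omega$ with place $v$
and radius $r$. If $v$ is nonarchimedean, let $\mathcal N_\omega$ consist of
the cell $Q$ of $x$. Then $\Delta_v(\log r)=(\mu_Y-\mu_{Y'})(Q)$. If $v$ is
archimedean, let $\lambda=\log(r/\theta)$, and let $\mathcal N_\omega$ consist
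of the $O(\theta^{-2})$ cells that meet the closed disc of radius
$\exp(\lambda)$ about $x$. Their union lies in the disc of radius
$\exp(\lambda+\theta)$, so
$$|\Delta_v(\lambda)|\le\sum_{Q\in\mathcal N_\omega}|\mu_Y-\mu_{Y'}|(Q)
+\bigl[(G_v+G_v')(\lambda+\theta)-(G_v+G_v')(\lambda)\bigr].$$
The term in square brackets lies in $[0,2]$, and its integral over $\lambda$
is $2\theta$. By Cauchy--Schwarz,
$$\sum_vd_v\int\Delta_v^2\ll\theta+\theta^{-2}
\int\sum_{Q\in\mathcal N_\omega}(\mu_Y-\mu_{Y'})^2(Q)\,d\omega.$$
For fine $\omega$, \eqref{eqpairs} gives
$(\mu_Y-\mu_{Y'})^2\le e+\zeta(\mu_Y+\mu_{Y'})$. Moreover, the set of fine
$\omega$ for which a given $y$ lies in a cell of $\mathcal N_\omega$ has measure
at most $h(x-y)+\log(2/\theta)$. The last integral is therefore
$O(\zeta R+\zeta\log(2/\theta))$, and \eqref{eqcdf} follows.

After integration by parts, coordinate $v$ of the vector in the lemma is
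$-\sqrt{d_v}\,I_v$, where
$I_v=\int\phi'(\lambda+\log|a|_v)\Delta_v(\lambda)\,d\lambda$. Split this
integral according to whether $\bigl|\lambda+\log|a|_v\bigr|\le b$.
H\"older's inequality gives
$|I_v|\ll b^{1/6}\|\Delta_v\|_3+b^{-1/2}\|\Delta_v\|_1$ for every $b>0$.
Optimising $b$ and using $|\Delta_v|\le1$, we get
$$I_v^2\ll\|\Delta_v\|_3^{3/2}\|\Delta_v\|_1^{1/2}
\le\Bigl(\int\Delta_v^2\Bigr)^{1/2}\Bigl(\int|\Delta_v|\Bigr)^{1/2}.$$
Now sum over $v$ with weights $d_v$, and apply Cauchy--Schwarz
and~\eqref{eqcdf}.
\end{proof}

For the rest of this section, and in Section~4, we fix $0<\eps\le1$, take $N$
large in terms of $\eps$, and put
\begin{equation}\label{eqparameters}
\beta=N^{-\eps/8},\qquad\zeta=N^{-\eps^2/1000},\qquad
D=\lceil\beta^{-2}\zeta^{-1}\rceil.
\end{equation}
Note that $\beta\le\zeta^{125}$, and that constants and powers of $\log N$ are
negligible compared with any fixed positive power of $1/\zeta$. Let
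$c_1=\min\{c_0,1\}/384$.

Given $x\in K$, a finite set $Y\subseteq K\setminus\{x\}$, and a power of two
$R$, we say that $(x,Y)$ is a \emph{flat star of scale $R$} if:
\begin{enumerate}[label={\rm(S\arabic*)}]
\item the $d_x$-diameter of $Y$ is at most $6R$;
\item every subset of $Y$ of $d_x$-diameter less than $c_1R$ has at most
$|Y|/5$ elements; and
\item for every $a\in K^*$, the averages of $\Phi(a(x-y))$ over any two
$D$-element subsets of $Y$ are at distance at most $\zeta^{1/20}\sqrt R$.
\end{enumerate}
This notion is invariant under invertible affine maps. Given a finite set $C$,
we call a cell $Q$ of $\omega$ \emph{$C$-light} if $\omega$ is fine and
$\mu_C(Q)\le\beta$. We write $\kappa_C(x,y)$ for the measure of the set of
$\omega$ for which $x$ and $y$ share a $C$-light cell.

\begin{proposition}\label{propdichotomy}
Let $B,C\subseteq K$ be disjoint sets of size $n\ge\beta^{-4}$. After possibly
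interchanging $B$ and $C$, and applying one invertible affine map to both, we
can find $B'\subseteq B$ and $C'\subseteq C$, with $|B'|\ge\zeta n$ and
$|C'|\ge\zeta^4n$, such that one of the following holds.
\begin{enumerate}[label={\rm(\alph*)}]
\item For every $x\in B'$, the pair $(x,C')$ is a flat star, of a scale $R_x$
that may depend on $x$.
\item There is a power of two $R$ such that all points of $B'\cup C'$ have
height at most $R$, and
$\ex_{x\in B'}\ex_{y\in C'}\kappa_{C'}(x,y)\ge\zeta R$.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin by choosing coordinates. The \emph{spread} of a finite set with at
least two points is $1+\max h\bigl((z_3-z_1)/(z_2-z_1)\bigr)$, the maximum being
over its points $z_1,z_2,z_3$ with $z_1\ne z_2$. The spread is affine invariant,
and a set of points of height at most $u$ has spread at most $4u+3$.

Let $J=\lceil\log_2(16/\zeta)\rceil$, so that $10^{-J}\ge2\zeta^4$. For
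$0\le j\le J$, let $\rho_j$ be the least spread of a subset of $B$, or of $C$,
with at least $10^{-j}n$ elements. Fix an index $j<J$ with
$\rho_{j+1}\ge\rho_j/2$ if there is one, and otherwise take $j=J$. Let $C_0$ be
a set attaining $\rho=\rho_j$. We may assume that $C_0\subseteq C$ and that
$0,1\in C_0$. Then $|C_0|\ge2\zeta^4n$, and the points of $C_0$ have height at
most $\rho$.

For $x\in B$, let $R_x$ be the least power of two that is at least
$\max\{\rho,h(x)\}$. Then (S1) holds for every subset of $C_0$. Call $x$
\emph{separating} if every subset of $C_0$ of $d_x$-diameter less than $c_1R_x$
has fewer than $|C_0|/10$ elements. For distinct $y,y'\in C_0$ and
$z=(x-y)/(x-y')$, we have $x=y'+(y'-y)/(z-1)$, and hence
$$d_x(y,y')\ge h(x)-6\rho.$$
If $h(x)\ge12\rho$, the right-hand side is at least $R_x/4$, so $x$ is
separating. Call $x$ \emph{far} if $h(x)\ge\rho/\zeta$.

\smallskip
\emph{Case 1: at least half of the points of $B$ are far.} Let $B'$ be the set
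of far points, and let $C'=C_0$. Far points are separating, which gives (S2).
Let $Y,Y'\subseteq C_0$ have size $D$. The sum $\sum_Q(\mu_Y-\mu_{Y'})^2$ is at
most $2-2\sum_Q\mu_Y\mu_{Y'}$, which is twice the proportion of pairs in
$Y\times Y'$ separated by $\omega$. Use this bound for coarse $\omega$, and the
bound $e\le\mu_Y^{(2)}+\mu_{Y'}^{(2)}$ for fine $\omega$.
Lemma~\ref{lempartitions} then gives $\mathcal D(Y,Y')\ll\rho\le\zeta R_x$ for
all $x\in B'$. Thus (S3) follows from Lemma~\ref{lemmeans}, and (a) holds.

\smallskip
\emph{Case 2: more than half of the points of $B$ are not far.} These points
form a set of spread at most $4\rho/\zeta+3$, so $\rho_1<8\rho/\zeta$. If $j$
were equal to $J$, we would have $\rho_1\ge2^{J-1}\rho\ge8\rho/\zeta$. Therefore
$j<J$ and $\rho_{j+1}\ge\rho/2$.

Suppose that $x\in B$ is not separating. Then $R_x<24\rho$, and some
$Y\subseteq C_0$ with $|Y|\ge|C_0|/10$ has $d_x$-diameter $u<24c_1\rho$. For
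$y_0\in Y$, the affine map $y\mapsto(x-y)/(x-y_0)$ sends $Y$ to points of height
at most $u$. Hence
$$\rho/2\le\rho_{j+1}\le4u+3\le\rho/4+3.$$
It follows that $\rho\le12$ and $u<c_0$. The set $Y$ contains a proportion
$\gg1$ of the three-element subsets of $C_0$, and by Theorem~\ref{thmbz} no such
subset can arise from two different points $x$. So only $O(1)$ points of $B$
fail to be separating. As $R_x$ takes $O(\log N)$ values on the points that
are not far, there is a set $B'$ of at least $\zeta n$ separating points with a
common value $R_x=R$.

If $\ex_{x\in B'}\ex_{y\in C_0}\kappa_{C_0}(x,y)\ge\zeta R$, then (b) holds with
$C'=C_0$. Otherwise the set
$$C'=\bigl\{y\in C_0:\ex_{x\in B'}\kappa_{C_0}(x,y)\le2\zeta R\bigr\}$$
has at least $|C_0|/2$ elements. Then (S2) holds, and to obtain (a) it remains
to check (S3).

Write \emph{light} for $C_0$-light, and call all other cells \emph{heavy}. Let
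$Y\subseteq C'$ have size $D$. Apply \eqref{eqidentity} to $B'$ and $Y$, use the
identity in~\eqref{eqpairs} on the heavy cells, and drop the term
$\mu^{(2)}_{B'}$ on the light ones. Since $|B'|\ge D$, this gives
\begin{multline*}
\int\Bigl(\sum_{\rm heavy}(\mu_{B'}-\mu_Y)^2+\sum_{\rm light}\mu_Y^{(2)}\Bigr)d\omega\\
\le2\int\sum_{\rm light}\mu_{B'}\mu_Y\,d\omega
+\frac1{D-1}\sum_{X\in\{B',Y\}}\int\sum_{\rm heavy}\mu_X(1-\mu_X)\,d\omega.
\end{multline*}
The first term on the right is at most $4\zeta R$, by the definition of $C'$.
In the second, the sum over cells is at most the proportion of pairs in $X^2$
separated by $\omega$. So the coarse $\omega$ contribute $O(R)$ to the integral.
A fine $\omega$ contributes at most $1$ to the integrand, and only if it has a
heavy cell. In that case $\sum_Q\mu^{(2)}_{C_0}\ge\beta^2/2$, and by
Lemma~\ref{lempartitions} such $\omega$ have measure $O(R/\beta^2)$. By the
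choice of $D$, the right-hand side is $O(\zeta R)$.

Adding this estimate for two sets $Y,Y'\subseteq C'$ of size $D$, and using the
triangle inequality on the heavy cells, we find that
$\mathcal D(Y,Y')\ll\zeta R$. Lemma~\ref{lemmeans} now gives (S3).
\end{proof}

\section{A packing bound in Hilbert space}

In this section we prove the estimate that will be applied to flat stars. It
involves no arithmetic. If all the vectors $m_Z$ below were zero, it would be a
simple double count of the pairs $(s,t)$ for which $\ip{U(s)}{V(t)}$ is large.
We approach this situation by reweighting $T$ so that the $m_Z$ lie near a
subspace of small dimension. The reweighting is modelled on the theorem of
Arora, Barak, and Steurer~\cite{abs} that a graph whose small sets expand has
few large eigenvalues.

\begin{proposition}\label{prophilbert}
Let $0<\delta<1$, let $N$ be large in terms of $\delta$, and put
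$\eta=(\log N)^{-3}$. Let $n,D\ge1$. Let $S$ and $T$ be finite sets, let
$\tau:T\to[1,\infty)$ satisfy $\tau(T)\le N^2$, and let $U$ and $V$ map $S$ and
$T$, respectively, into the unit ball of a real Hilbert space.

Consider a finite family of sets $Z\subseteq S\times T$ with weights $w_Z>0$,
such that $\sum_{Z\ni(s,t)}w_Z\le\tau(t)$ for all $s,t$. Suppose that each $Z$
has at least $n$ elements, with distinct second coordinates, and that for each
$Z$ there is a vector $m_Z$ in the unit ball such that:
\begin{enumerate}
\item $\ip{U(s)}{V(t)-m_Z}\ge\eta$ for all $(s,t)\in Z$; and
\item for every $u$ in the unit ball, $|\ip{u}{V(t)-m_Z}|\le N^{-\delta}$ for all
but at most $D$ of the pairs $(s,t)\in Z$.
\end{enumerate}
Then
$$\sum_Zw_Z|Z|\le N^{2\delta}D\,\frac{|S|\,\tau(T)}{n}.$$
\end{proposition}

\begin{proof}
Let $W$ be the left-hand side. Since $W\le|S|\tau(T)$, we may assume that
$n\ge N^{2\delta}D$, and also that $W>0$. Write $t\in Z$ if $t$ is the second
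coordinate of an element of $Z$, and write $f_Z=\ex_{t\in Z}f(t)$ for a function
$f$ on $T$.

\smallskip
\emph{Step 1: reweighting.} Define a probability measure and a quadratic form by
$$\pi(t)=\frac1{2W}\sum_{Z\ni t}w_Z+\frac{\tau(t)}{2\tau(T)},\qquad
\Psi(f)=\frac1W\sum_Zw_Z|Z|f_Z^2.$$
Put $\sigma=\delta/8$ and $q=2/(1+\sigma)$. Let $f\ge0$ maximise $\Psi$ on the
unit sphere of $L^q(\pi)$, and let $\Psi_0\ge\Psi(1)=1$ be the maximum. Wherever
$f(t)>0$, the Lagrange condition reads
$$\frac1W\sum_{Z\ni t}w_Zf_Z=\Psi_0\,\pi(t)f(t)^{q-1}.$$
Choose a random triple $(Z,s,t)$, with $(s,t)\in Z$, with probability
$w_Zf_Zf(t)/(\Psi_0W)$. Then $t$ has law $\nu=\pi f^q$. Since $\nu(t)\le1$ and
$\pi(t)\ge1/(2N^2)$, we have
$f(t)^{2-q}=f(t)^{q\sigma}\le2N^{\delta/4}$. Therefore
\begin{equation}\label{eqconditional}
\pr(s,t\mid Z)=\frac{f(t)}{|Z|f_Z},\qquad
\pr(Z\mid t)\le2N^{\delta/4}\,\frac{f_Z}{f(t)}\,\frac{w_Z}{W\pi(t)}.
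\end{equation}
Let $L=N^{\delta/2}$, and call the triple \emph{regular} if
$1/L\le f(t)/f_Z\le L$. By the first formula, $f(t)<f_Z/L$ has probability at
most $1/L$. By the second, and the bound $\sum_{Z\ni t}w_Z\le2W\pi(t)$, the
event $f_Z<f(t)/L$ has probability at most $4N^{\delta/4}/L$. So the triple is
regular with probability $1-O(N^{-\delta/4})$. Using also
$\pi(t)\ge\tau(t)/(2\tau(T))$, we obtain from~\eqref{eqconditional} that
\begin{equation}\label{eqregular}
\pr(s,t,\hbox{regular}\mid Z)\le\frac Ln,\qquad
\pr(s,\hbox{regular}\mid t)\le4N^{\delta/4}L\,\frac{\tau(T)}W.
\end{equation}

\smallskip
\emph{Step 2: few large eigenvalues.} Let $P$ be the operator on $L^2(\nu)$
given by $Pg=\ex[\,\ex[g(t)\mid Z]\mid t\,]$. It is a self-adjoint Markov
operator with spectrum in $[0,1]$. By the maximality of $f$,
$$\ip{g}{Pg}=\ex\bigl(\ex[g(t)\mid Z]\bigr)^2=\Psi(fg)/\Psi_0
\le\|fg\|_{L^q(\pi)}^2=\|g\|_{L^q(\nu)}^2.$$
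With all norms now taken with respect to $\nu$, H\"older's inequality gives
$$\|Pg\|_2^2\le\ip{g}{Pg}\le\|g\|_1^{2\sigma}\|g\|_2^{2(1-\sigma)}.$$
For $t$ in the support of $\nu$, let $g_t=\mathbf 1_{\{t\}}/\nu(t)$. Each
$P^jg_t$ has $L^1$ norm $1$, so by induction
$\|P^jg_t\|_2^2\le\nu(t)^{-(1-\sigma)^j}$. Fix $j$, depending only on $\delta$,
with $(1-\sigma)^j\le\delta/4$. As $|T|\le N^2$,
$$\operatorname{tr}P^{2j}=\sum_t\nu(t)\|P^jg_t\|_2^2
\le\sum_t\nu(t)^{1-\delta/4}\le N^{\delta/2}.$$
Hence at most $\eta^{-8j}N^{\delta/2}\le N^\delta$ eigenvalues of $P$ exceed
$\eta^4$.

On the support of $\nu$, write $V=\sum_i\chi_iu_i$, where the $\chi_i$ are an
orthonormal basis of eigenfunctions of $P$, with eigenvalues $\lambda_i$, and the
$u_i$ are vectors with $\sum_i\|u_i\|^2\le1$. Let $\mathcal V$ be the span of the
$u_i$ with $\lambda_i>\eta^4$, and let $\Pi$ be the orthogonal projection onto
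$\mathcal V^\perp$. Then $\dim\mathcal V\le N^\delta$, and
$m_Z'=\ex[V(t)\mid Z]$ satisfies
$$\ex\|\Pi m_Z'\|^2=\sum_i\lambda_i\|\Pi u_i\|^2\le\eta^4.$$
Applying ii) in the direction of $m_Z'-m_Z$, together with~\eqref{eqregular}, gives
$$\|m_Z'-m_Z\|\le N^{-\delta}+2DL/n+2\pr(\hbox{not regular}\mid Z).$$
It follows that $\ex\|\Pi m_Z\|\le2\eta^2$.

\smallskip
\emph{Step 3: counting.} Apply ii) to each vector of an orthonormal basis of
$\mathcal V$. For all but $N^\delta D$ elements of $Z$, this shows that
$\|(1-\Pi)(V(t)-m_Z)\|\le N^{-\delta/2}$. By~\eqref{eqregular}, the exceptions
that are regular have probability at most $N^\delta DL/n\le N^{-\delta/2}$.
Consequently, with probability at least $1/2$, the triple is regular and
$$\|\Pi m_Z\|\le\eta/4,\qquad\|(1-\Pi)(V(t)-m_Z)\|\le\eta/4.$$
Call this event $\mathcal G$.

Say that $s'\in S$ \emph{matches} $t$ if $\ip{U(s')}{\Pi V(t)}\ge\eta/2$, and let
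$M(t)$ be the number of $s'$ that match $t$. On $\mathcal G$, condition i) shows
that $s$ matches $t$. If $\|\Pi m_Z\|\le\eta/4$ and $s'$ matches $t$, then
$\ip{\Pi U(s')}{V(t)-m_Z}\ge\eta/4>N^{-\delta}$. For such $Z$, condition ii)
therefore gives $\sum_{t\in Z}M(t)\le D|S|$. By~\eqref{eqregular},
$\ex[M(t)\mathbf 1_{\mathcal G}]\le LD|S|/n$.

By Markov's inequality, with probability at least $1/4$ the triple is regular,
$s$ matches $t$, and $M(t)\le4LD|S|/n$. The second bound in~\eqref{eqregular} now
yields
$$\frac14\le\frac{4LD|S|}{n}\cdot4N^{\delta/4}L\,\frac{\tau(T)}W.$$
Thus $W\le64N^{5\delta/4}D|S|\tau(T)/n$, which is enough.
\end{proof}

\section{Differences and ratios on rectangles}

Here we prove Theorem~\ref{thmpacking}. Proposition~\ref{propdichotomy} controls
heights only within one rectangle, and the scales of different rectangles may be
unrelated. To compare them, we give every point a short list of centres that
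serves all scales at once. The construction uses the least-element lists of
Cohen~\cite{cohen}; see also~\cite{ckr}.

\begin{lemma}\label{lemlists}
Let $(X,d)$ be a pseudometric space with at most $N$ points, where $N\ge4$, and
let $\tau$ be a positive function on $X$. There are sets $L(z)\subseteq X$, for
$z\in X$, with
$$\sum_z\tau(z)|L(z)|\ll\tau(X)\log^2N,$$
such that the following holds. For every nonempty $Y\subseteq X$ of diameter at
most $u$, there is a point $g$ with $g\in L(z)$ and $d(z,g)\le5u\log N$ for all
$z\in Y$.
\end{lemma}

\begin{proof}
Order $X$ uniformly at random, and put $g$ in $L(z)$ if $g$ is the first point of
the closed ball of radius $d(z,g)$ about $z$. The $k$th nearest point to $z$ is
included with probability at most $1/k$, so $\ex|L(z)|\ll\log N$.

Given $Y$, choose $z_0\in Y$ and let $u_0=\max_{z\in Y}d(z_0,z)$. Let $X_j$ be the
closed ball of radius $(2j+1)u_0$ about $z_0$. There is $0\le j\le\log_2N$ with
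$|X_{j+1}|\le2|X_j|$. With probability at least $1/2$, the first point $g$ of
$X_{j+1}$ lies in $X_j$. In that case every $z\in Y$ satisfies
$d(z,g)\le(2j+2)u_0\le5u\log N$. Also $g\in L(z)$, because the ball of radius
$d(z,g)$ about $z$ is contained in $X_{j+1}$.

This event depends only on $(z_0,u_0)$, for which there are at most $N^2$
choices. Take the union of the lists from $\lceil3\log_2N\rceil$ independent
orderings. Every $Y$ is then served with probability at least $1-1/N$, and by
Markov's inequality the size bound holds with probability at least $1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmpacking}]
We may assume that $\eps\le1$ and $1\notin T$, and we use the
parameters~\eqref{eqparameters}.

We may also assume that $F=K$ is a number field. To see this, let $X$ be the
union of $S$, $T$ and all the sets $B_i,C_i$. Adjoin to $\QQ[X]$ the inverses of
all nonzero elements of the form $x$, $x-y$, $x-y-s$ or $y-tx$, with
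$x,y,s,t\in X$. By the Nullstellensatz, this finitely generated algebra has a
homomorphism onto a number field. The homomorphism is injective on $X$, sends
no point of $X$ to zero, and preserves both good and bad pairs.

For real $u\ge1$, let $\Lambda(u)$ be the least constant such that
$$W\le\Lambda(u)\bigl(|S|\tau(T)/n+W^*\bigr)$$
for every positive integer $n\le u$ and every packing by rectangles of width at
least $n$, in any number field, with $|S|,\tau(T)\le N$. By~\eqref{eqtrivial},
$\Lambda(u)\le u$. We shall prove that
\begin{equation}\label{eqrecursion}
\Lambda(u)\le\beta^{-4}+\zeta^{-15}\Lambda(\beta u)\qquad
\hbox{for }\beta^{-4}<u\le N.
\end{equation}
At most $8/\eps$ iterations then give the theorem, since
$$\Lambda(N)\le\beta^{-4}(2\zeta^{-15})^{8/\eps}
=2^{8/\eps}N^{\eps/2+3\eps/25}\le N^\eps.$$

Consider, then, a packing of width at least $n$, where $\beta^{-4}<n\le N$.
Replace each rectangle by all its $n\times n$ subrectangles, with equal weights
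chosen so that the total weight on each pair is unchanged. This preserves $W$
and $W^*$. The rectangles in which more than a proportion $\zeta^6$ of the pairs
are bad have mass at most $\zeta^{-6}W^*$, and we set them aside.

Apply Proposition~\ref{propdichotomy} to each remaining rectangle. Interchanging
the two sides of all rectangles turns a packing for $(S,T)$ into one for
$(-S,T^{-1})$, with the function $t\mapsto\tau(1/t)$. So, at the cost of a
factor of $2$, it suffices to treat the rectangles that need no interchange.
Among these, let $W_a$ and $W_b$ be the masses of those satisfying (a) and (b).
Then \eqref{eqrecursion} follows from the two bounds
\begin{align}
W_a&\le\beta^{-3}\,|S|\tau(T)/n,\label{eqWa}\\
W_b&\le\zeta^{-14}\Lambda(\beta n)\bigl(|S|\tau(T)/n+W^*\bigr).\label{eqWb}
\end{align}

We keep the original coordinates. For a point $z$ of a given rectangle, we
write $\hat z$ for its image under the affine map of
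Proposition~\ref{propdichotomy}. Put $\ell=30\log N$. Apply Lemma~\ref{lemlists},
with the pseudometric $h(z/z')$, to $S$ with unit weights and to $1-T$ with the
weights $\tau$. Denote the lists of $s$ and of $1-t$ by $L(s)$ and $L'(t)$.

Fix a rectangle and a point $x\in B'$, and let $R$ denote $R_x$ in case (a), and
the common scale in case (b). As $y$ runs over the points of $C'$ for which
$(x,y)$ is good, the numbers $s=x-y$ form a set of diameter at most $6R$. So do
the numbers $1-t=(x-y)/x$, where $t=y/x$. Provided there is such a $y$, we may
therefore fix \emph{centres} $g,g'$ such that, for all these $y$,
\begin{equation}\label{eqcentres}
g\in L(s),\quad g'\in L'(t),\quad h(s/g)\le\ell R,\quad
h\bigl((1-t)/g'\bigr)\le\ell R.
\end{equation}

\smallskip
\emph{Proof of~\eqref{eqWa}.} Let $\tilde S$ be the set of triples $(s,g,R)$ in
which $s\in S$, $g\in L(s)$, and $R$ is a power of two with
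$c_1R/2\le h(s/g)\le\ell R$. Define $\tilde T$ in the same way, using
$g'\in L'(t)$ and $h((1-t)/g')$, and put $\tau(t,g',R)=\tau(t)$. Each pair $(s,g)$
or $(t,g')$ admits $O(\log\ell)$ values of $R$. Hence
$|\tilde S|\ll\ell^3|S|$ and $\tau(\tilde T)\ll\ell^3\tau(T)$, and in particular
$\tau(\tilde T)\le N^2$. The vectors
$$U(s,g,R)=\frac{\Phi(s/g)}{\sqrt{2\ell R}},\qquad
V(t,g',R)=\frac{\Phi((1-t)/g')}{\sqrt{2\ell R}}$$
lie in the unit ball.

Consider a rectangle satisfying (a). It has at most
$\zeta^6n^2\le\zeta|B'||C'|$ bad pairs. So for at least half of the points
$x\in B'$, the pair $(x,y)$ is good for at least nine tenths of the points
$y\in C'$. Fix such an $x$, with its scale $R$ and centres $g,g'$. The points
$y\in C'$ with $h((x-y)/g)<c_1R/2$ form a set of $d_x$-diameter less than $c_1R$,
and so do those with $h((1-y/x)/g')<c_1R/2$. By (S2), there is a set
$Y\subseteq C'$ with $|Y|\ge|C'|/2$ such that
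$$s_y=(x-y,g,R)\in\tilde S\quad\hbox{and}\quad t_y=(y/x,g',R)\in\tilde T
\qquad\hbox{for all }y\in Y.$$

Let $m=\ex_{y\in Y}V(t_y)$. By (S2) again, at least three fifths of the pairs
$y,y'\in Y$ have $d_x(y,y')\ge c_1R/3$. Lemma~\ref{lemmonotone} now gives
$$\ex_{y\in Y}\ip{U(s_y)}{V(t_y)-m}
=\tfrac12\ex_{y,y'\in Y}\ip{U(s_y)-U(s_{y'})}{V(t_y)-V(t_{y'})}\gg\ell^{-2}.$$
Each term on the left is at most $2$, so a proportion $\gg\ell^{-2}$ of them are
at least $(\log N)^{-3}$. Let $Z$ be the set of the corresponding pairs
$(s_y,t_y)$, let $m_Z=m$, and give $Z$ the weight of the rectangle. Then
$|Z|\ge\zeta^5n$, and condition i) of Proposition~\ref{prophilbert} holds.

To check ii), let $u$ lie in the unit ball, and consider the numbers
$\ip{u}{V(t_y)}$ for $y\in Y$. By (S3) with $a=1/(xg')$, the average of the $D$
largest and the average of the $D$ smallest differ by at most $\zeta^{1/20}$.
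The other numbers, and the mean $\ip um$, lie between these two averages. Thus
ii) holds with $2D$ in place of $D$, and with $N^{-\delta}=\zeta^{1/20}$.

A pair $(s_y,t_y)$ determines the good pair $(x,y)$, and it belongs to at most
one set $Z$ from each rectangle. The condition on the weights is therefore
inherited from the packing. Each rectangle supplies at least $\zeta n/2$ sets
$Z$, so Proposition~\ref{prophilbert} gives
$$\tfrac12\zeta^6W_a\le\sum_Zw_Z|Z|\ll
\zeta^{-1/10}D\,\frac{\ell^6|S|\tau(T)}{\zeta^5n}.$$
Since $D\le2\beta^{-2}\zeta^{-1}$ and $\beta\le\zeta^{125}$, this
proves~\eqref{eqWa}.

\smallskip
\emph{Proof of~\eqref{eqWb}.} For a power of two $R$ and a fine $\omega$, with
place $v$ and radius $r$, let
$$S_{R,\omega}=\bigl\{s\in S:\ h(s/g)\le\ell R\hbox{ and }|s/g|_v\le\sqrt r
\hbox{ for some }g\in L(s)\bigr\}.$$
Define $T_{R,\omega}\subseteq T$ in the same way, using $(1-t)/g'$ with
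$g'\in L'(t)$. Write $\iint$ for the operation
$\sum_RR^{-1}\int_{\rm fine}d\omega$. For $z\in K^*$, the set of fine $\omega$
with $|z|_v\le\sqrt r$ has measure $2h(z)$, and the sum of $2h(z)/R$ over the
powers of two $R\ge h(z)/\ell$ is at most $4\ell$. Hence
\begin{equation}\label{eqoverlap}
\iint|S_{R,\omega}|\ll\ell^3|S|,\qquad\iint\tau(T_{R,\omega})\ll\ell^3\tau(T).
\end{equation}

Consider a rectangle satisfying (b), with scale $R$, and let $x\in B'$. If $x$
has centres $g,g'$, there are $a_x,b_x\in K^*$ such that
$$(x-y)/g=a_x(\hat x-\hat y),\qquad(1-y/x)/g'=b_x(\hat x-\hat y)$$
for all $y\in C'$. Taking $y$ with $(x,y)$ good, we see from~\eqref{eqcentres}
that $a_x$ and $b_x$ have height at most $\ell R+3R\le2\ell R$. If $x$ has no
centres, put $a_x=b_x=1$.

Say that a fine $\omega$ \emph{masks} $x$ if
$\max\{|a_x|_v,|b_x|_v\}>r^{-1/2}$. These $\omega$ have measure at most
$8\ell R$. For fixed $x$ and $\omega$, the points $\hat x$ and $\hat y$ share a
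light cell for at most a proportion $\beta$ of the $y\in C'$; here lightness
refers to the image of $C'$. So if, for each $x$, we ignore the $\omega$ that
mask it, the average in (b) is still at least
\begin{equation}\label{equnmasked}
\zeta R-8\beta\ell R\ge\zeta R/2.
\end{equation}

Now fix $R$, a fine $\omega$, and a power of two $k\le\beta n$. From each
rectangle satisfying (b) with scale $R$, and each of its light cells $Q$, form
the subrectangle
$$\{x\in B':\hat x\in Q,\ \omega\hbox{ does not mask }x\}
\times\{y\in C':\hat y\in Q\}.$$
Its width is at most $\beta n$. Keep it, with the weight of its parent, if its
width lies in $[k,2k)$. A pair in this subrectangle has
$|\hat x-\hat y|_v\le r$. If the pair is good, it follows that
$x-y\in S_{R,\omega}$ and $y/x\in T_{R,\omega}$. Subrectangles with the same parent
are disjoint. We have thus built a packing for $(S_{R,\omega},T_{R,\omega})$ with
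no new bad pairs. Let $W_{k,R,\omega}$ and $W^*_{k,R,\omega}$ be its mass and bad
mass.

We have the three estimates
$$\sum_k\iint W_{k,R,\omega}\ge\tfrac12\zeta^6W_b,\qquad
\sum_k\iint W^*_{k,R,\omega}\le3W^*,\qquad
W_{k,R,\omega}\le\frac{4k}nW_b.$$
The first follows from~\eqref{equnmasked} and $|B'||C'|\ge\zeta^5n^2$. The second
follows from Lemma~\ref{lempartitions}, as $h(\hat x-\hat y)\le3R$. For the third,
a subrectangle with sides $b,c$ and width less than $2k$ has $bc\le2k(b+c)$, and
the sides of the subrectangles of one parent add up to at most $2n$.

Call $(k,R,\omega)$ \emph{wasteful} if $|S_{R,\omega}|>\zeta^{-7}(k/n)|S|$.
By~\eqref{eqoverlap}, for each $k$ the wasteful $(R,\omega)$ have measure
$O(\zeta^7\ell^3n/k)$ under $\iint$. There are $O(\ell)$ values of $k$. By the
third estimate, wasteful triples contribute $O(\zeta^7\ell^4W_b)$ to the first,
which is less than $\zeta^6W_b/4$. For every other triple, the definition of
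$\Lambda$ gives
$$W_{k,R,\omega}\le\Lambda(\beta n)\Bigl(\zeta^{-7}
\frac{|S|\,\tau(T_{R,\omega})}n+W^*_{k,R,\omega}\Bigr).$$
Summing and integrating, with~\eqref{eqoverlap} and the second estimate, we get
$$\zeta^6W_b\ll\Lambda(\beta n)\Bigl(\zeta^{-7}\ell^4
\frac{|S|\,\tau(T)}n+W^*\Bigr).$$
This proves~\eqref{eqWb}, and with it the theorem.
\end{proof}

\section{Energy and expander bounds}

Theorems~\ref{thmenergy} and~\ref{thmrenyi} follow from
Theorem~\ref{thmpacking} by a suitable choice of rectangles.

\begin{proof}[Proof of Theorem~\ref{thmenergy}]
The set $A$ is the union of two sets, each disjoint from its own negative. So we
may assume that $A\cap(-A)=\emptyset$. Let $A_z=A\cap zB$. For a power of two
$n\le|A|$, consider the rectangles $A_z\times(-A_z)$ with $n\le|A_z|<2n$, each with
weight $1$. If $(x,-x')$ lies in the rectangle indexed by $z$, then
$(x/z,x'/z)\in B^2$, and this happens for at most $r_B(x'/x)$ values of $z$. We
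therefore have a packing without bad pairs for
$$S=A+A,\qquad T=-B/B,\qquad\tau(t)=r_B(-t),$$
and $\tau(T)=|B|^2$. Theorem~\ref{thmpacking}, with
$N=\max\{N_0,|A|^2|B|^2\}$, gives
$$\sum_{z:\,n\le|A_z|<2n}|A_z|^3\le2nW\le2N^\eps|A+A||B|^2.$$
It remains to sum over $n$ and rescale $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmrenyi}]
We may assume that $m$ is large. Let $p$ be the mass function of $X(Y+Z)$. A
finitely supported law of min-entropy at least $m$ is a mixture of uniform laws
on sets of size $n=\lfloor\exp m\rfloor$~\cite{cg}, and $\sum_zp(z)^\alpha$ is
concave in $p$. So, as in~\cite{ggk}, we may take $X,Y,Z$ to be uniform on sets
$A,B,C$ of size $n$. Passing to subsets of size $\lceil n/4\rceil$ increases
$\sum_zp(z)^\alpha$ by at most a constant factor. We may thus also assume that
the three sets avoid $0$, and that $B\cap(-C)=\emptyset$.

Suppose that $\sum_zp(z)^\alpha\le n^{(1-\alpha)(2-\eps)}$, and let
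$S=\{z:p(z)\ge n^{-2+\eps/2}\}$. Then
$$|S|\le n^{2-\eps/2},\qquad\sum_{z\notin S}p(z)\le n^{-(1-\alpha)\eps/2}.$$
The rectangles $aB\times(-aC)$, for $a\in A$, with weight $1$, form a packing for
this $S$, for $T=-C/B$, and for $\tau(t)=|\{(b,c)\in B\times C:-c/b=t\}|$. Here
$W=n^3$ and $\tau(T)=n^2$, while both $W^*$ and $|S|\tau(T)/n$ are at most
$n^{3-(1-\alpha)\eps/2}$. For large $n$ this contradicts
Theorem~\ref{thmpacking}, applied with $N=n^2$ and with $(1-\alpha)\eps/8$ in
place of $\eps$.
\end{proof}

\section{The sum-product theorem}

We now deduce Theorem~\ref{thmmain}. By a \emph{quadruple} in $A$ we mean
$(a,b,a',b')\in A^4$ with $a/b=a'/b'$. There are $E(A)$ quadruples, and
$E(A)\ge|A|^4/|AA|$ by Cauchy--Schwarz.

In the next two lemmas, $0<\eps<1$ is fixed, and $A\subseteq F^*$ is a set with
$A\cap(-A)=\emptyset$ whose size $n$ is large in terms of $\eps$. We write
$S=A+A$, $r=r_A$ and $E=E(A)$. We apply Theorem~\ref{thmpacking} with $N=n^2$ and
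with $\eps/2$ in place of $\eps$, so that it loses a factor of $n^\eps$.

The first lemma finds many quadruples in which the ratios $a/b$ and $b'/b$ are
not both very popular.

\begin{lemma}\label{lemtworatios}
There are $n_1,n_2>0$ with $n_1n_2=n^{2\eps}|S|$ such that at least
$n^{-2\eps}E$ quadruples satisfy $r(a/b)<2n_1$ and $r(b'/b)\le n_2$.
\end{lemma}

\begin{proof}
Let $A_t=\{b\in A:tb\in A\}$, so that $|A_t|=r(t)$. Choose a power of two $n_1$
such that the rectangles $A_t\times(-A_t)$ with $n_1\le r(t)<2n_1$, each with
weight $1$, have mass $W\gg E/\log n$. Put $n_2=n^{2\eps}|S|/n_1$. A pair
$(b,-b')$ in the rectangle indexed by $t$ corresponds to the quadruple
$(tb,b,tb',b')$, so it lies in at most $r(b'/b)$ rectangles. We have a packing for
$T=\{u:r(-u)>n_2\}$ and $\tau(u)=r(-u)$, with $\tau(T)\le\min\{n^2,E/n_2\}$. By
Theorem~\ref{thmpacking},
$$W\le n^\eps\Bigl(\frac{|S|E}{n_1n_2}+W^*\Bigr)=n^{-\eps}E+n^\eps W^*.$$
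Thus $W^*\ge n^{-2\eps}E$, and $W^*$ counts quadruples of the required kind.
\end{proof}

The second shows that almost every element takes part in many unpopular ratios.

\begin{lemma}\label{lemunpopular}
Let $M=n^{7\eps-1}|S|$. For all but at most $2n^{1-3\eps}$ elements $b'\in A$,
there are at least $n^{1-2\eps}$ elements $c\in A$ with $r(c/b')\le M$.
\end{lemma}

\begin{proof}
Let $B$ be the set of exceptions, and suppose that it is nonempty. Apply
Theorem~\ref{thmpacking} to the single rectangle $B\times(-A)$, with weight $1$,
with $T=\{u:r(-u)>M\}$ and $\tau=1$. Since $|T|\le n^2/M$,
$$|B|n\le n^\eps\Bigl(\frac{|S|n^2}{M|B|}+|B|n^{1-2\eps}\Bigr).$$
For large $n$ this gives $|B|^2\le2n^{2-6\eps}$.
\end{proof}

We combine these lemmas with Theorem~\ref{thmenergy} through submodularity. The
use of the third energy to count collisions of $(a,b,c)\mapsto(ac,bc)$ goes back
to Schoen and Shkredov~\cite{ss}, and in this form to Rudnev and
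Stevens~\cite{rs}. An inequality similar in shape to~\eqref{eqcube} below is
used for convex sets by Cushman, Demeter, and Wu~\cite{cdw}.

\begin{proof}[Proof of Theorem~\ref{thmmain}]
We may assume that $\eps<1$, that $|A|$ is large and, after passing to a subset
of comparable size, that $0\notin A$ and $A\cap(-A)=\emptyset$.

We first arrange that no element lies in too many quadruples. Let
$k=\lceil3\log_2|A|\rceil$, and let $A'$ minimise $E(A')/|A'|^k$ among the
nonempty subsets of $A$. Comparison with $A$ gives
$(|A|/|A'|)^k\le E(A)\le|A|^3$, so $|A'|\ge|A|/2$. For $x\in A'$, comparison with
$A'\setminus\{x\}$ gives $E(A'\setminus\{x\})\ge(1-k/|A'|)E(A')$. Replace $A$ by
$A'$, and use the notation of the lemmas. Every element of $A$ now lies in
$O(n^{-1}E\log n)$ quadruples.

In particular, only $O(n^{-3\eps}E\log n)$ quadruples contain an exceptional
element of Lemma~\ref{lemunpopular}. This is less than half the number supplied
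by Lemma~\ref{lemtworatios}. Hence the set
$$\mathcal Q=\bigl\{(a,b,a',b',c)\in A^5:\ a/b=a'/b',\ r(a/b)<2n_1,\
r(b'/b)\le n_2,\ r(c/b')\le M\bigr\}$$
has at least $n^{1-5\eps}E$ elements. Choose $(a,b,a',b',c)$ uniformly from
$\mathcal Q$, and set
$$Y_1=(ac,a'),\qquad Y_2=(bc,b'),\qquad Y_0=\frac{ac}{a'}=\frac{bc}{b'}.$$
Each of $Y_1,Y_2$ determines $Y_0$ and takes values in $AA\times A$.
By~\eqref{eqsubmod},
$$\Eta(Y_0)+\Eta(Y_1,Y_2)\le2\log\bigl(n|AA|\bigr).$$

Fix the value of $Y_0$. There are at most $n$ choices for $b$. The ratio
$c/b'=Y_0/b$ is then known, which leaves at most $M$ choices for $(b',c)$. Finally
$a'/a=b'/b$ is known, which leaves at most $n_2$ choices for $(a,a')$. Thus
$$\Eta(Y_0)\ge\Eta_\infty(Y_0)\ge\log\frac{|\mathcal Q|}{nMn_2}.$$

Two elements of $\mathcal Q$ with the same value of $(Y_1,Y_2)$ have the form
$(a,b,a',b',c)$ and $(za,zb,a',b',c/z)$ for some $z\in F^*$. There are at most
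$\sum_zr(z)^3=E_3(A,A)$ choices for $(z,a,b,c)$, and then fewer than $2n_1$ choices
for $(a',b')$. Thus
$$\Eta(Y_1,Y_2)\ge\Eta_2(Y_1,Y_2)\ge\log\frac{|\mathcal Q|^2}{2n_1E_3(A,A)}.$$

The last three displays give
$|\mathcal Q|^3\le2n^3|AA|^2\,M\,n_1n_2\,E_3(A,A)$. Here $M=n^{7\eps-1}|S|$ and
$n_1n_2=n^{2\eps}|S|$, while $E_3(A,A)\ll_\eps n^{2+2\eps}|S|$ by
Theorem~\ref{thmenergy}. Therefore
\begin{equation}\label{eqcube}
E^3\ll_\eps n^{1+26\eps}\,|AA|^2\,|A+A|^3.
\end{equation}
Since $E\ge n^4/|AA|$, we conclude that $|A+A|^3|AA|^5\gg_\eps n^{11-26\eps}$. The
theorem follows on rescaling $\eps$.
\end{proof}

\end{document}
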